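\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\usepackage[centering,width=6in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\CC{{\mathcal C}}
\def\AA{{\mathfrak A}}

\begin{document}

\title[Symmetric Cantor sets of uniqueness]{On the characterization of\\ symmetric Cantor sets of uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the sequences of dissection ratios which produce a symmetric Cantor set of uniqueness form a complete coanalytic set. Hence no Borel criterion extends the theorem of Salem and Zygmund to variable ratios. The proof combines signed measures of the kind used by Kahane and Kaufman with a random sampling argument, and places the resulting finite configurations at separated scales of one symmetric set.

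As an application, we obtain a symmetric set of multiplicity that supports no nonzero Rajchman measure and is not a set of spectral synthesis. The Cantor--Lebesgue measure of every set we construct is pointwise absolutely normal.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Sets of uniqueness.}
Let $\T=\R/\Z$ and $e(x)=e^{2\pi ix}$. A set $E\subset\T$ is a \textbf{set of uniqueness} if no nonzero trigonometric series converges to zero at every point outside $E$. Otherwise it is a \textbf{set of multiplicity}. A distribution on $\T$ is a \textbf{pseudomeasure} if its Fourier coefficients are bounded, and a \textbf{pseudofunction} if they tend to zero. A measure which is a pseudofunction is a \textbf{Rajchman measure}. For closed $E$ it is classical that
\begin{equation}\label{eq:PF}
E \text{ is a set of multiplicity}\iff E\text{ supports a nonzero pseudofunction}
\end{equation}
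(see \cite[Chapter V]{KS} or \cite[Chapter II]{KL}).

Piatetski-Shapiro \cite{PS} discovered that pseudofunctions cannot be replaced by measures in \eqref{eq:PF}. K\"orner \cite{Ko} and Kaufman \cite{Ka73} went further and constructed Helson sets of multiplicity. Their examples also fail spectral synthesis. Here a closed set $E$ is a \textbf{set of spectral synthesis} if every pseudomeasure supported by $E$ annihilates every function that vanishes on $E$ and belongs to the Wiener algebra $A=A(\T)$.

Kaufman \cite{Ka84} and Solovay later proved that the closed sets of uniqueness form a complete coanalytic family (see \cite[Chapter IV]{KL}). An explicit description can therefore be expected only within special families of sets.

\subsection{Symmetric sets.}
For $\xi=(\xi_n)_{n\ge1}\in(0,1/2)^{\N}$, the \textbf{symmetric set} with dissection ratios $\xi_n$ is
$$
E_\xi=\Big\{\sum_{n\ge1}\omega_n\,\xi_1\cdots\xi_{n-1}(1-\xi_n):\ \omega_n\in\{0,1\}\Big\}.
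$$
Independent uniform digits $\omega_n$ define its \textbf{Cantor--Lebesgue measure} $\mu_\xi$. Consider the following statements.
\begin{enumerate}
\item[(A).] $E_\xi$ is a set of multiplicity.
\item[(B).] $E_\xi$ supports a nonzero Rajchman measure.
\item[(C).] $\mu_\xi$ is a Rajchman measure.
\end{enumerate}
Clearly $(C)\Rightarrow(B)\Rightarrow(A)$. If $\xi_n$ is constant, the Salem--Zygmund theorem says that all three hold when $1/\xi_1$ is not a Pisot number, and that all three fail when it is \cite{Sa}. Varj\'u and Yu \cite{VY} extended the classification of sets of uniqueness to self-similar sets.

Much less is known for variable ratios. Meyer \cite[Chapter VIII]{Me} proved that $E_\xi$ is a set of uniqueness when $\sum\xi_n^2<\infty$. Lai and Xie \cite[Section 7]{LX} recently pointed out that the general case has had no satisfactory answer since then. Related recent work on Moran sets can be found in \cite{LSX,FWZ}. The problem is the following.

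\smallskip
\noindent{\bf (Qu):} Is there an explicit condition on $\xi$ that decides (A)? In particular, is (A) equivalent to (B) or to (C)?
\smallskip

The theorem of Kaufman and Solovay does not address {\bf (Qu)}, because the sets in its proof are not symmetric. The restriction matters: among symmetric sets, (B) is a Borel condition (see Section \ref{sec:open}). Spectral synthesis is known for the triadic Cantor set \cite{He}, and for further symmetric sets studied in \cite{Me}. We know of no earlier symmetric set for which it fails.

\subsection{Main Results and Contributions}
We answer {\bf (Qu)} in the negative. The results can be summarized as follows.
\begin{enumerate}
\item Theorem \ref{thm:complete} shows that no Borel condition on $\xi$ is equivalent to (A).
\item Theorem \ref{thm:PS} shows that $(A)\nRightarrow(B)$, and that spectral synthesis can fail for a symmetric set.
\item Theorem \ref{thm:main} is the technical core and implies both.
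\item Theorem \ref{thm:normal} shows that the conclusion in (1) persists for the absolutely normal sets of uniqueness of \cite{LX}.
\end{enumerate}

\begin{thm}\label{thm:complete}
The set of $\xi\in(0,1/2)^\N$ for which $E_\xi$ is a set of uniqueness is complete coanalytic. In particular, it is neither Borel nor analytic.
\end{thm}

This excludes every criterion built from continuous functions of $\xi$ by inequalities, limits and quantifiers over integers. It also excludes every criterion for uniqueness that asks for a sequence of frequencies or polynomials satisfying a Borel condition.

\begin{thm}\label{thm:PS}
There is $\xi\in(0,1/4]^\N$ such that $E_\xi$ is a set of multiplicity, supports no nonzero Rajchman measure, and is not a set of spectral synthesis.
\end{thm}

A \textbf{tree} is a set of finite sequences of positive integers that is closed under taking initial segments. It is \textbf{well-founded} if it has no infinite branch. The trees form a compact subset of $2^{\N^{<\N}}$.

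\begin{thm}\label{thm:main}
There is a continuous map $T\mapsto\xi(T)\in(0,1/4]^\N$ on the space of trees with the following properties.
\begin{enumerate}
\item $E_{\xi(T)}$ is a set of uniqueness if and only if $T$ is well-founded.
\item $E_{\xi(T)}$ supports no nonzero Rajchman measure.
\item If $T$ has an infinite branch, then $E_{\xi(T)}$ is not a set of spectral synthesis.
\end{enumerate}
\end{thm}

Following \cite{LX}, a compact set of uniqueness is \textbf{absolutely normal} if its absolutely normal points are dense in it and have the same Hausdorff dimension as the set.

\begin{thm}\label{thm:normal}
For every tree $T$, $\mu_{\xi(T)}$-almost every point is absolutely normal. The set of $\xi$ for which $E_\xi$ is an absolutely normal set of uniqueness is not Borel.
\end{thm}

\subsection{Outline of the Proof.}
The known constructions of the Piatetski-Shapiro phenomenon keep only those points at which certain averages take prescribed values. In a symmetric set no points can be discarded. We can only choose the lengths attached to the digits. The proof has three steps.

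\smallskip
\noindent\underline{\it Step I: A finite model.}
On a finite cube of digits we average many exponentials of random linear forms. The average is essentially a function $s$ which is close to $1$ on the whole cube. Nevertheless, a signed measure of mass one on the cube almost annihilates all nontrivial short products of these exponentials. Its Walsh coefficients and those of $1-s$ are controlled by the same weight.

\smallskip
\noindent\underline{\it Step II: Realization on the line.}
We build a symmetric set on which the exponentials of Step I are close to characters of $\T$. Additional digits make all unwanted Fourier coefficients small.

\smallskip
\noindent\underline{\it Step III: Coding a tree.}
Infinite products of the functions $1-s$ give functions $f_{j,i}$ that vanish on the set and tend weakly to $1$ as $i\to\infty$. We arrange that prescribed products $f_{1,i_1}\cdots f_{k,i_k}$ annihilate all pseudomeasures on the set. A nonzero pseudofunction then exists exactly when some infinite sequence avoids all the prescribed tuples.

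\smallskip
Several ingredients have earlier sources. Lemma \ref{lem:rho} is a quantitative variant of a lemma of Kahane used by Kaufman \cite{Ka73}; see also \cite{LO}. The repeated correction of $1-s$ follows Kaufman's construction. The averaging over signs is close in spirit to Meyer's treatment of ultrathin sets \cite{Me}. Lemma \ref{lem:filler} adapts the classical divisibility argument for Cantor sets with rational ratio (see \cite[Chapter XIV]{Ba}).

Section \ref{sec:prelim} contains three preliminary lemmas. Sections \ref{sec:I}, \ref{sec:II} and \ref{sec:III} carry out the three steps. The other theorems are proved in Section \ref{sec:rest}, and Section \ref{sec:open} lists some open questions.

\section{Preliminaries}\label{sec:prelim}

We write $\|\alpha\|$ for the distance from $\alpha\in\R$ to $\Z$, and $\|\rho\|$ for the total variation of a measure $\rho$. A \emph{bit} is a variable $\omega_b\in\{0,1\}$, and $\sigma_b=(-1)^{\omega_b}$ is its sign.

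\subsection{An algebra attached to a symmetric set}
Let $r_1,r_2,\dots$ be positive numbers with
\begin{equation}\label{eq:lac}
r_{b+1}\le r_b/4,\qquad \sum_b r_b\le 1/50,\qquad\text{and let}\quad E=\Big\{\sum_b r_b\omega_b\Big\}.
\end{equation}
Let $\AA$ be the quotient of $A$ by the closure of the ideal of functions vanishing \emph{near} $E$. It is a commutative Banach algebra, with norm $\|\cdot\|_E$. If $f\in\AA$ and $S$ is a pseudomeasure on $E$, then $fS$ is a well-defined pseudomeasure on $E$, and
$$\sup|\widehat{fS}|\le\|f\|_E\sup|\widehat S|.$$
If $S$ is a pseudofunction, so is $fS$. A function of finitely many bits has a smooth extension that is locally constant near $E$. We identify it with the class of this extension in $\AA$.

\begin{lem}\label{lem:alg}
There is an absolute constant $C_0$ with $\|\omega_b\|_E\le C_02^b$ for all $b$. Let $q\in\Z$, and let $Z=\sum g_b\omega_b$ be a real linear form in finitely many bits. If $d_b\equiv qr_b-g_b\pmod 1$ and $\Sigma=\sum_b|d_b|\,\|\omega_b\|_E<\infty$, then
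$$\|e(qx)-e(Z)\|_E\le e^{2\pi\Sigma}-1.$$
\end{lem}

\begin{proof}
Fix a smooth $\varphi$ supported in $(-1/2,1/2)$ and equal to $1$ near $[0,1/3]$. The $2^n$ points $x_\omega=\sum_{b\le n}r_b\omega_b$ are $r_n$-separated, and the corresponding piece of $E$ lies in $[x_\omega,x_\omega+r_n/3]$. So $\varphi((x-x_\omega)/r_n)$ represents the indicator of that piece.

For smooth $f$ supported in $(-1/2,1/2)$ and $0<r\le1$, the $A$-norm of $f((x-x_0)/r)$ is at most $C\|f\|_{C^2}$. Taking $f=\varphi$ proves the first claim. Taking $f(u)=\varphi(u)(e(qr_nu)-1)$ gives, for large $n$,
$$\Big\|e(qx)-e\Big(q\sum_{b\le n}r_b\omega_b\Big)\Big\|_E\le C|q|2^nr_n,$$
which tends to zero. Hence $e(Z)=e(qx)\exp(-2\pi i\sum_b d_b\omega_b)$ in $\AA$, and the estimate follows.
\end{proof}

\subsection{A lacunary sequence of integers}
Put $\theta=9/2$. Given an integer $a_0\ge2$, define $a_{i+1}=\lceil\theta a_i\rceil$. Then $\theta a_i\le a_{i+1}\le5a_i$, and $a_i=a\theta^i+O(1)$ for some $a>0$.

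\begin{lem}\label{lem:filler}
There are absolute constants $C_1,\kappa>0$ such that, with $\psi(u)=C_1(\log(2+u))^{-\kappa}$,
$$\prod_{i=0}^h|\cos\pi a_i\alpha|\le\psi(a_h\|\alpha\|)\qquad\text{for all }h\ge a_0\text{ and }\alpha\in\R.$$
\end{lem}

\begin{proof}
We may assume that $0<\alpha\le1/2$ and that $a_h\alpha$ is large. Let $n_i$ be an integer nearest to $a_i\alpha$, and call $i$ \emph{good} if $\|a_i\alpha\|\ge1/22$. We have $2a_{i+1}-9a_i\in\{0,1\}$. So if neither $i$ nor $i+1$ is good, then $|2n_{i+1}-9n_i|<1$, that is, $2n_{i+1}=9n_i$. Consequently, if $[i,i+l]$ contains no good index, then $2^l$ divides $n_i$.

Let $i_0$ be the first index with $a_{i_0}\alpha\ge1$. Put $l_0=1$ if $i_0>0$, and $l_0=\lceil\log h\rceil$ if $i_0=0$. In both cases $0<n_{i_0+l}\le25^l<2^{5l}$ for $l\ge l_0$, so $[i_0+l,i_0+6l]$ contains a good index. Taking $l=l_0,7l_0,49l_0,\dots$ gives at least $\log_7((h-i_0)/l_0)-1$ good indices up to $h$.

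If $i_0>0$, then $a_h\alpha\le5^{h-i_0+1}$. If $i_0=0$, then $a_h\alpha\le h5^h$. In both cases there are at least $c\log\log(a_h\alpha)$ good indices, with $c>0$ absolute. Each contributes a factor at most $\cos(\pi/22)$.
\end{proof}

\subsection{A signed measure}

\begin{lem}\label{lem:rho}
For every $D\in\N$ there is a finitely supported real measure $\rho_D$ of mass one on $[0,1]$ such that
$$
\Big|\int e^{-pX}d\rho_D(p)\Big|\le\frac2{DX}+\frac2{D^2}\quad(X>0),\qquad
\Big|\int p^je^{-pX}d\rho_D(p)\Big|\le D^j\quad(X,j\ge0).
$$
\end{lem}

\begin{proof}
Let $T_D$ be the Chebyshev polynomial and
$$Q(z)=\frac{1-T_D(z)}{D^2(1-z)}=\sum_{l<D}Q_lz^l .$$
Then $Q(1)=1$ and $0\le Q\le1$ on $[-1,1]$, since $Q(\cos\phi)$ is a normalized Fej\'er kernel. Give the point $l/D$ the mass $Q_l$. The first integral is $Q(z)$ with $z=e^{-X/D}$, and $1-z\ge X/(D+X)$. This proves the first bound.

The second integral is $(D^{-1}z\frac{d}{dz})^jQ(z)$. Markov's inequality says that $\sup|P'|\le D^2\sup|P|$ on $[-1,1]$ when $\deg P\le D$. Applying it $j$ times proves the second bound.
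\end{proof}

\section{Proof of Theorem \ref{thm:main} (I): Setup and Notations}\label{sec:I}

\subsection{Blocks}
A \textbf{block} of size $B$ consists of $3B$ bits $\omega_l,\omega_l',\omega_l''$, $1\le l\le B$. Its \textbf{variables} are $y_l=(-1)^{\omega_l+\omega_l'}$, and we put $y_W=\prod_{l\in W}y_l$.

Given integers $D\ge1$ and $0\le K\le D$, set $\delta=K/D$, $R=3DK$ and
$$
s=\prod_{l=1}^B\cos\big(\sqrt{\delta/B}\,(\omega_l-\omega_l')\big)=\prod_{l=1}^B(1-\beta+\beta y_l),
$$
where $\beta=\frac12(1-\cos\sqrt{\delta/B})\le\delta/(4B)$. Write $1-s=\sum_WA_Wy_W$. Then
\begin{equation}\label{eq:AW}
\sum_W|A_W|\le\frac\delta2,\qquad\sum_W|A_W|\,R^{\max(|W|,1)}\le2e^{K^2}.
\end{equation}
Indeed, $\sum_{W\ne\emptyset}|A_W|=A_\emptyset\le\delta/4$, and the second sum is at most $R\delta/4+(1+\beta R)^B$ with $R\delta=3K^2$. It is important that the second bound does not depend on $D$.

For $p\in[0,1]$, let $\pi_p$ be the following probability measure on the block. The pairs $(\omega_l,\omega_l')$ and the bits $\omega_l''$ are all independent, each bit is uniform, and $\omega_l\neq\omega_l'$ with probability $p$. We call $\pi_0$ the \textbf{idle measure}. If $K\ge1$, we call $\int\pi_p\,d\rho_D(p)$ the \textbf{active measure}. Both have mass one and total variation at most $\|\rho_D\|$.

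\begin{lem}\label{lem:block}
Fix $K,D$, a finite set $\CC$, numbers $\lambda_c\in(0,1]$ for $c\in\CC$, and $C_*,H\ge1$, $\gamma>0$. There are integers $B,m$, numbers $\lambda_c'\ge\lambda_c/2$, and real affine forms $z_{c,i}$ $(c\in\CC,\ 1\le i\le m)$ in the bits of a block of size $B$, with the following properties.
\begin{enumerate}
\item For every $c$, the expansion in products of signs
$$\frac1{m\lambda'_c}\sum_{i}e(z_{c,i})-s=\sum_Ub_U\prod_{b\in U}\sigma_b$$
satisfies $\sum_U|b_U|\,C_*^{|U|}\le\gamma$.
\item Let $k=(k_{c,i})$ be an integer vector with $\|k\|_1\le H$, and put $k_c=(k_{c,i})_i$. For every $W$, and for $\nu$ idle or active,
$$\Big|\int y_W\,e\Big(\sum_{c,i}k_{c,i}z_{c,i}\Big)d\nu\Big|\le\Theta\prod_c\lambda_c^{\|k_c\|_2^2}+\gamma .$$
Here $\Theta=1$ if $\nu$ is idle. If $\nu$ is active, then $\Theta=R^{|W|}$ for $k=0$ and $\Theta=6R^{|W|}/K$ for $k\neq0$.
\end{enumerate}
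\end{lem}

\begin{proof}
Let $B\to\infty$, put $m=\lfloor\exp(B^{2/3})\rfloor$, and write $\lambda_c=e^{-t_c/2}$. With independent uniform random signs $\varepsilon_l^{c,i},\tilde\varepsilon_l^{c,i}$, define
$$
2\pi z_{c,i}=\sqrt{\delta/B}\,\sum_l\varepsilon_l^{c,i}(\omega_l-\omega_l')+\sqrt{t_c/B}\,\sum_l\tilde\varepsilon_l^{c,i}\sigma_l''.
$$
For every value of the bits, the expectation of $e(z_{c,i})$ is $\lambda_c's$, where $\lambda_c'=\cos^B\sqrt{t_c/B}$ tends to $\lambda_c$.

We can write $e(z_{c,i})=\prod_b(\cos\phi_b+i\sigma_b\sin\phi_b)$ with $|\phi_b|\le M/\sqrt B$, where $M$ does not depend on $B$. The coefficient indexed by $U$ is thus bounded by $(M/\sqrt B)^{|U|}$. By independence in $i$,
$$
\mathbb E\sum_U|b_U|C_*^{|U|}\le\frac{(1+MC_*/\sqrt B)^{3B}}{\lambda_c'\sqrt m}\le\frac{e^{3MC_*\sqrt B}}{\lambda_c'\sqrt m}\longrightarrow0 .
$$
By Hoeffding's inequality, two independent random sign vectors of length $B$ have inner product larger than $B^{9/10}$ in modulus with probability at most $2\exp(-B^{4/5}/2)$. There are only $O(m^2)$ pairs. So for large $B$ we can fix signs for which (1) holds and all these inner products are at most $B^{9/10}$ in modulus.

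For $\|k\|_1\le H$, write
$$2\pi\sum k_{c,i}z_{c,i}=\sum_lu_l(\omega_l-\omega_l')+\sum_lu_l''\sigma_l''.$$
Uniformly in $k$, all $u_l$ and $u_l''$ are $O(B^{-1/2})$, and
$$\sum_lu_l^2=\delta\|k\|_2^2+o(1),\qquad\sum_l(u''_l)^2=\sum_ct_c\|k_c\|_2^2+o(1).$$
The integral in (2) with respect to $\pi_p$ equals
$$
\prod_l\cos u_l''\ \cdot\ I(p),\qquad I(p)=\prod_{l\in W}(1-p-p\cos u_l)\prod_{l\notin W}(1-p+p\cos u_l).
$$
The first factor is $\prod_c\lambda_c^{\|k_c\|_2^2}+o(1)$, and $|I(p)|\le1$. This settles the idle case.

For the active case, fix $W_0$ with $(3D)^{W_0}\ge\|\rho_D\|$. If $|W|>W_0$, then $|\int I\,d\rho_D|\le(3D)^{|W|}$ trivially. If $|W|\le W_0$, then
$$I(p)=(1-2p)^{|W|}e^{-pX}+o(1),\qquad X=\delta\|k\|_2^2/2,$$
uniformly. Lemma \ref{lem:rho} then gives $|\int I\,d\rho_D|\le(3D)^{|W|}+o(1)$. For $W\ne\emptyset$ we have $(3D)^{|W|}\le R^{|W|}/K$. For $W=\emptyset$ and $k\neq0$ we have $X\ge\delta/2$, and Lemma \ref{lem:rho} gives the bound $6/K+o(1)$. This proves (2) for large $B$.
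\end{proof}

\subsection{Schemes and their constants}\label{sub:const}
A \textbf{scheme} is an infinite sequence of \textbf{steps}, each of which creates a new block. A \textbf{monomial} is a product, possibly empty, of finitely many variables of these blocks.

The input of step $n$ consists of integers $K_n,D_n$ as above and a finite nonempty list $(\chi_c,\lambda_c)_{c\in\CC_n}$. Here $0<\lambda_c\le1$, and $\chi_c$ is a monomial in the variables of earlier steps. From this input we select the following objects, in the order given. They all depend on $n$, although we usually omit the index.

\begin{enumerate}
\item $V_n=\prod_{l\le n}\|\rho_{D_l}\|$ and $\gamma=2^{-n-5}/V_n$.
\item $\Lambda\ge1$ with $\psi(\Lambda/4)\le\gamma$. Let $\mathcal K=\{\Lambda\sum_{i\ge0}\omega_i\theta^{-i}\}$. Since $\theta>3$, the set $\mathcal K-\mathcal K$ is null. So there is $g\in[5\Lambda,6\Lambda]$ such that $\mathcal K$ and $g+\mathcal K$ are disjoint modulo one. Fix $\phi\in C^\infty(\T)$ equal to $1$ near $\mathcal K$ and to $-1$ near $g+\mathcal K$, and put $C_*=\|\phi\|_A$.
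\item $\eta\in(0,1/2)$ with $(2/\lambda_c)(e^{6\pi\eta C_*}-1)\le2^{-n-1}$ for all $c\in\CC_n$.
\item $H_1\ge1/\eta$ with $\psi(\eta H_1/2)\le\gamma$, and then $H\ge1$ with
$$\big(\cos(\pi/(20H_1))\big)^{H/(H_1+1)}\le\gamma.$$
\item The block, of size $B_n$, and the forms $z_{c,i}$ given by Lemma \ref{lem:block}. We apply that lemma with $\gamma/\Pi_n$ in place of $\gamma$, where $\Pi_n=\prod_{l<n}C_{*,l}^{2B_l}$. The function $s$ of this block is denoted by $s_n$.
\item The linear forms $Z_{c,i}$, obtained by adding $\frac12\sum\omega_b$ to the linear part of $z_{c,i}$, where $b$ runs over the bits occurring in $\chi_c$. Thus
\begin{equation}\label{eq:Z}
e(Z_{c,i})=\zeta_{c,i}\,\chi_c\,e(z_{c,i})\quad\text{with constants }|\zeta_{c,i}|=1.
\end{equation}
\item $L=2+8\Lambda+\max_{c,i}|Z_{c,i}|$, where $|Z|$ is the sum of the moduli of the coefficients of $Z$.
\end{enumerate}
The input of a step may depend on everything selected in earlier steps. The table recalls the role of each constant.

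\begin{center}\small
\begin{tabular}{ll}
\toprule
Notation & Role\\ \midrule
$V_n$, $\gamma$ & total variation up to step $n$, and the tolerance in step $n$\\
$\Lambda$, $\eta$ & widths of the wide and narrow zones of Section \ref{sec:II}\\
$g$, $\phi$, $C_*$ & used to recover one bit with norm at most $C_*$\\
$H_1$, $H$ & cutoffs beyond which a frequency is negligible\\
$L$ & bound for the total size of a zone\\ \bottomrule
\end{tabular}
\end{center}

\subsection{Weights and margins}
Suppose that each step is declared idle or active, with $K_n\ge1$ for the active ones. The \textbf{weight} $w(\chi)$ of a monomial is the product of $R_n=3D_nK_n$ over the distinct variables in $\chi$ that belong to active steps $n$. Note that $w\ge1$ and $w(\chi\chi')\le w(\chi)w(\chi')$. The \textbf{margin} of step $n$ is
$$
\varkappa_n=\begin{cases}\max_{c\in\CC_n}\lambda_c\,w(\chi_c)&\text{if the step is idle},\\[1mm]
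6\max_\chi w(\chi)/K_n&\text{if the step is active},\end{cases}
$$
where $\chi$ runs over all products of the monomials $\chi_c$, $c\in\CC_n$.

\begin{pro}\label{pro:real}
For every scheme there is a set $E$ as in \eqref{eq:lac}, whose bits include those of all the blocks, with the following properties.
\begin{enumerate}
\item For every $n$ and $c\in\CC_n$ there is a trigonometric polynomial $P_c$ with spectrum in $[n,\infty)$ such that
$$\|P_c\|_A\le2/\lambda_c,\qquad\|P_c-\chi_cs_n\|_E\le2^{-n}.$$
\item If the steps can be declared idle or active so that $\varkappa_n\le1$ for all $n$ and $\varkappa_n\to0$, then $E$ supports a nonzero pseudofunction.
\end{enumerate}
\end{pro}

\section{Proof of Theorem \ref{thm:main} (II): Realization on the line}\label{sec:II}

This section proves Proposition \ref{pro:real}.

\subsection{Construction of the set}
We build $E$ from consecutive \textbf{zones} $j=1,2,\dots$. Zone $j$ has a \textbf{width} $\ell_j$, a linear form $Z_j=\sum_bg_{j,b}\omega_b$ called its \textbf{load}, and new \textbf{filler bits} $\omega_{j,0},\dots,\omega_{j,h_j}$. It is \textbf{wide} if $\ell_j=\Lambda$ and \textbf{narrow} if $\ell_j=\eta$. Step $n$ contributes the following zones, in this order:
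\begin{enumerate}
\item[(a)] one wide zone with load $0$;
\item[(b)] for each bit $\omega_b$ of the block, a wide zone with load $g\omega_b$;
\item[(c)] for each pair $(c,i)$, a narrow zone with load $Z_{c,i}$;
\item[(d)] one wide zone with load $0$;
\item[(e)] for each filler bit $\omega_b$ of the zones in (c), a wide zone with load $g\omega_b$.
\end{enumerate}
A filler bit is \emph{born} in its own zone, and a bit of a block is born in its zone of type (b).

Let $L_j$ be the constant $L$ of the step containing zone $j$. Put $a_{j,0}=\lceil100L_{j+1}\rceil$ and $a_{j,i+1}=\lceil\theta a_{j,i}\rceil$, and define
$$N_j=\lceil a_{j,h_j}/\ell_j\rceil,\qquad q_1=\lceil100L_1\rceil,\qquad q_{j+1}=N_jq_j .$$
The integer linear form
$$X_j=\sum_{i=0}^{h_j}a_{j,i}\,\omega_{j,i}+\sum_b\lfloor N_jg_{j,b}\rfloor\,\omega_b$$
is the $j$-th digit of our set. That is, the numbers $r_b$ are defined by
\begin{equation}\label{eq:x}
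x=\sum_j\frac{X_j}{q_{j+1}}=\sum_br_b\,\omega_b .
\end{equation}

The integers $h_j\ge a_{j,0}$ are chosen one after another. If zone $j$ lies in step $n$ and its load involves $p_j$ bits, we require
\begin{equation}\label{eq:N}
N_j\ge2^j\gamma^{-1}H_1V_{n+1}\,q_j\,(L_{j+1}+p_j),\qquad\log N_j\ge(\log\ell_{j+1})^2.
\end{equation}
One more largeness condition appears in Lemma \ref{lem:norms}. All conditions on $h_j$ involve only the earlier zones and the first $n+1$ steps of the scheme.

By \eqref{eq:N}, we have $\ell_j/2\le a_{j,h_j}/N_j\le\ell_j$ and $|X_j|\le L_jN_j$, where $|X_j|$ is the sum of the moduli of the coefficients. The total contribution of the zones after $j$ to \eqref{eq:x} is therefore at most
\begin{equation}\label{eq:Delta}
\Delta_j:=\sum_{i>j}L_i/q_i\le2L_{j+1}/q_{j+1}.
\end{equation}

If $\omega_b$ is born in zone $j$ and has coefficient $a$ in $X_j$, then $a\ge a_{j,0}$, and so
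$$|r_b-a/q_{j+1}|\le\Delta_j\le a/(50q_{j+1}).$$
The coefficients of the bits born in one zone have successive ratios at least $\theta$. For a zone of type (b) this uses $g\ge5\Lambda$. Bits born in later zones have $r_b\le\Delta_j$. Number the bits by zone of birth, and within a zone by decreasing coefficient. Then $r_{b+1}\le r_b/4$ and $\sum r_b\le\Delta_0\le1/50$, so \eqref{eq:lac} holds.

\subsection{The polynomials}

\begin{lem}\label{lem:norms}
If each $h_j$ is large enough, the following hold, with the constants of the step containing zone $j$.
\begin{enumerate}
\item If zone $j$ is wide with load $g\omega_b$, then $\|\sigma_b\|_E\le C_*$ and $\|\omega_b\|_E\le C_*$.
\item If zone $j$ is narrow, then $\|e(q_jx)-e(Z_j)\|_E\le e^{6\pi\eta C_*}-1$.
\end{enumerate}
\end{lem}

\begin{proof}
Modulo one, $q_jx$ differs from $X_j/N_j$ by at most $q_j\Delta_j\le2L_{j+1}/N_j$.

(1) Since $a_{j,i}=a\theta^i+O(1)$, the distance from $X_j/N_j$ to $g\omega_b+\mathcal K$ tends to zero uniformly as $h_j\to\infty$. For large $h_j$, the function $\phi(q_jx)$ is therefore locally constant near $E$ and equal to $\sigma_b$ on $E$. Its $A$-norm is $C_*\ge1$, and $\omega_b=(1-\sigma_b)/2$.

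(2) We apply Lemma \ref{lem:alg}. Let $M$ be the number of bits born up to zone $j$. The filler bits of zone $j$ have norm at most $C_*$, by (1) and their zones of type (e). Their coefficients $a_{j,i}/N_j$ thus contribute at most $\frac97\eta C_*$ to $\Sigma$.

Apart from these terms, $|d_b|\le(1+2L_{j+1})/N_j$ for $b\le M$. For $b>M$ we take $d_b=q_jr_b\le4^{M+1-b}q_j\Delta_j$. Using $\|\omega_b\|_E\le C_02^b$, we get
$$\Sigma\le\tfrac97\eta C_*+O(2^ML_{j+1}/N_j).$$
Now $M-h_j$ does not depend on $h_j$, while $N_j\ge4^{h_j}$. Hence $\Sigma\le3\eta C_*$ for large $h_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:real}(1)]
Let $j(c,i)$ be the zone with load $Z_{c,i}$, and put
$$P_c(x)=\frac1{m\lambda_c'}\sum_i\overline{\zeta_{c,i}}\,e(q_{j(c,i)}x).$$
Its spectrum and its $A$-norm are as required. By Lemma \ref{lem:norms}(2), \eqref{eq:Z} and the choice of $\eta$, it is within $2^{-n-1}$ of $\chi_c(m\lambda_c')^{-1}\sum_ie(z_{c,i})$ in $\AA$. By Lemma \ref{lem:norms}(1), $\|\chi_c\|_E\le\Pi_n$, and each sign of the block has norm at most $C_*$. So Lemma \ref{lem:block}(1) shows that the last function is within $\gamma\le2^{-n-1}$ of $\chi_cs_n$.
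\end{proof}

\subsection{The pseudofunction}
Fix a declaration as in Proposition \ref{pro:real}(2). Let $\nu_n$ be the product of the idle or active measure on the $n$-th block with the uniform measure on the filler bits of step $n$. Then $\nu^{(n)}=\nu_1\otimes\dots\otimes\nu_n$ has mass one and total variation at most $V_n$.

For $t\in\Z$ and $j\ge0$, let $\alpha_j\in[-1/2,1/2)$ be congruent to $t/q_{j+1}$ modulo one. For $j\geq1$ we have
\begin{equation}\label{eq:digits}
\tau_j:=N_j\alpha_j=k_j+\alpha_{j-1}\quad\text{with }k_j\in\Z .
\end{equation}
Only finitely many $k_j$ are nonzero. If $k_i=0$ for all $i\ge j$, then $|t|\le q_j/2$.

Let $j_n$ be the last zone of step $n$. For a monomial $\chi$ in the variables of the first $n$ steps, put
$$F_n(\chi,t)=\int\chi\ e\Big(\sum_{j\le j_n}\alpha_jX_j\Big)d\nu^{(n)},\qquad F_0(1,t)=1 .$$

\begin{lem}\label{lem:F}
We have $|F_n(\chi,t)|\le(2-2^{-n})w(\chi)$. Moreover,
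$$
|F_n(1,t)|\le\begin{cases}2\varkappa_n+2^{-n}&\text{if $k_j\ne0$ for some zone $j$ of step $n$},\\|F_{n-1}(1,t)|+2^{-n}&\text{otherwise.}\end{cases}
$$
\end{lem}

\begin{proof}
We use induction on $n$. All zones below belong to step $n$. Put
$$\Phi_j=\prod_i|\cos\pi a_{j,i}\alpha_j|.$$
Lemma \ref{lem:filler} gives $\Phi_j\le\psi(\ell_j|\tau_j|/2)$. All the claims hold if $|F_n(\chi,t)|\le2^{-n}$, so assume that this fails. Recall that $32V_n\gamma=2^{-n}$.

\emph{Wide zones.} The filler bits of a wide zone $j$ occur only in $X_j$. Integrating them gives a factor of modulus $\Phi_j$, so $|F_n|\le V_n\Phi_j$. By the choice of $\Lambda$, every wide zone must have $|\tau_j|<1/2$. Hence $k_j=0$ and $\tau_j=\alpha_{j-1}$ there.

A wide zone with nonzero load is preceded by a wide zone of the same step, so $|\tau_j|\le1/N_{j-1}$. Deleting the loads of all wide zones therefore changes the phase by at most $\sum_j L_j/N_{j-1}\le\gamma$, by \eqref{eq:N}. This changes $F_n$ by at most $2\pi V_n\gamma$.

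\emph{Narrow zones.} After this deletion, the filler bits of each narrow zone also occur in that zone only. Hence
$$|F_n|\le V_n\prod_{j\text{ narrow}}\Phi_j+2\pi V_n\gamma,$$
and the product must exceed $\gamma$. By the choice of $H_1$, every narrow zone has $|\tau_j|\le H_1$.

Each narrow zone has an index $i$ with $1/(10H_1)\le a_{j,i}/N_j\le1/(2H_1)$, since the successive ratios are at most $5$. If $k_j\neq0$, then $1/2\le|\tau_j|\le H_1$, and this index gives $\Phi_j\le\cos(\pi/(20H_1))$. Also $|k_j|\le H_1+1$. By the choice of $H$, the vector $k=(k_{c,i})$ of the integers $k_j$ of the narrow zones satisfies $\|k\|_1\le H$.

Now replace each term $\alpha_j\lfloor N_jg_{j,b}\rfloor$ of a narrow zone by $k_jg_{j,b}$. By \eqref{eq:digits} and \eqref{eq:N}, this changes the phase by at most
$$\sum_{j\text{ narrow}}\Big(\frac{H_1p_j}{N_j}+\frac{H_1L_j}{N_{j-1}}\Big)\le2\gamma .$$

\emph{Factorization.} Write $\chi=\chi'y_W$, with $\chi'$ in the earlier variables, and put $\chi^k=\prod_{c,i}\chi_c^{k_{c,i}}$. By \eqref{eq:Z}, the modified integral is a product of three factors:
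\begin{itemize}
\item $F_{n-1}(\chi'\chi^k,t)$;
\item the integral in Lemma \ref{lem:block}(2);
\item a number of modulus at most one, from the filler bits and the constants $\zeta_{c,i}$.
\end{itemize}
The errors add up to at most $(6\pi+1)V_n\gamma\le2^{-n}$. Thus
\begin{equation}\label{eq:rec}
|F_n(\chi,t)|\le|F_{n-1}(\chi'\chi^k,t)|\ \Theta\prod_c\lambda_c^{\|k_c\|_2^2}+2^{-n}.
\end{equation}

If $k=0$, then $\chi^k=1$ and $\Theta=w(y_W)$. If $k\ne0$, we claim that
$$w(\chi^k)\,\Theta\prod_c\lambda_c^{\|k_c\|_2^2}\le\varkappa_n\,w(y_W).$$
For an active step this is the definition of the margin. For an idle step the left side is at most $\prod_{c:\,k_c\ne0}\lambda_cw(\chi_c)$, and each factor is at most $\varkappa_n\le1$. All assertions now follow from \eqref{eq:rec} and the induction hypothesis.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:real}(2)]
Let $S_n$ be the image of $\nu^{(n)}$ under the map $\omega\mapsto\sum r_b\omega_b$, summed over the bits born in the first $n$ steps. It is a signed measure of mass one on $E$. By \eqref{eq:N} and \eqref{eq:Delta}, $V_{n+1}\Delta_{j_n}\le2^{-n}$. For smooth $f$ this gives
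$$|\langle S_{n+1}-S_n,f\rangle|\le2^{-n}\sup|f'|.$$
So $S_n$ converges to a distribution $S$ supported by $E$, with $\widehat S(0)=1$. For the same reason, $\widehat S(-t)=\lim_nF_n(1,t)$.

Suppose that $|t|>q_j/2$, where zone $j$ lies in step $n$. The last step containing a nonzero $k_i$ then has index at least $n$. Applying Lemma \ref{lem:F} from that step on gives
$$|\widehat S(-t)|\le2\sup_{l\ge n}\varkappa_l+2^{1-n}.$$
Hence $S$ is a pseudofunction.
\end{proof}

\section{Proof of Theorem \ref{thm:main} (III): Completion of the proof}\label{sec:III}

Zones play no role in this section, and we reuse the letters $j,k,p$. Fix a tree $T$. A tuple $(i_1,\dots,i_k)\in\N^k$, $k\ge1$, is \textbf{forbidden} if $T$ contains no sequence $(n_1,\dots,n_k)$ with $n_j\le i_j$ for all $j$.

\subsection{The scheme of a tree}
The elements $a=(j,i)$ of $\N^2$ are called \textbf{chains}. Fix a bijection $a\mapsto p(a)$ from $\N^2$ to $\N$. The scheme consists of finite \textbf{rounds} $p=1,2,\dots$. Chain $a$ has exactly one step in each round $p\ge p(a)$. We write $s_{a,p}$ for the function $s$ of that step.

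All chain steps of round $p$ use the same integers $K=\mathsf K_p$ and $D=\mathsf D_p$, and hence the same $\delta_p=\mathsf K_p/\mathsf D_p$ and $\mathsf R_p=3\mathsf D_p\mathsf K_p$. Put $\mathsf K_1=6$. For $p\geq2$ put $\mathsf K_p=6p\,\mathsf R_{p-1}^{B}$, where $B$ is the largest block size in round $p-1$. Then choose $\mathsf D_p$ so large that
\begin{equation}\label{eq:D}
2(p+1)\delta_p\le2^{-p},\qquad3p\,\big(2e^{\mathsf K_p^2}\big)^p\le2^{-p}\mathsf R_p .
\end{equation}
Round $p$ consists of the following steps.
\begin{enumerate}
\item \emph{One initial step}, for the chain $a=(j,i)$ with $p(a)=p$. Its list is the single pair $(1,1/j)$.
\item \emph{One continuation step} for each chain with $p(a)<p$. Its list consists of all pairs $(y_W,1/p)$, where $y_W$ is a monomial in the block of that chain in round $p-1$.
\item \emph{One test step} for each forbidden tuple $(i_1,\dots,i_k)$ with $p(j,i_j)\le p$ for all $j\le k$. Note that $k\le p$. This step has $K=0$ and $D=1$, so its function $s$ is $1$. Its list consists of all pairs
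$$\Big(y_{W_1}\cdots y_{W_k},\ \ p^{-1}\,\mathsf R_p^{\,1-\sum_j\max(|W_j|,1)}\Big),$$
where $y_{W_j}$ is a monomial in the block of the chain $(j,i_j)$ in round $p$.
\end{enumerate}
Let $E$ be the set given by Proposition \ref{pro:real}.

\subsection{Trees with an infinite branch}

\begin{lem}\label{lem:ill}
If $T$ has an infinite branch $(n_j)_{j\ge1}$, then $E$ supports a nonzero pseudofunction.
\end{lem}

\begin{proof}
Declare all steps of the chain $(j,i)$ active if $i\ge n_j$, and idle otherwise. Declare all test steps idle. We check the margins in round $p$.

An active step has margin at most $1/p$, by the choice of $\mathsf K_p$. An idle continuation step has margin $1/p$, because its monomials have weight one. An idle initial step of a chain $(j,i)$ has margin $1/j$, and for each $j$ there are only finitely many such steps.

A forbidden tuple has $i_j<n_j$ for some $j$, so one of its chains is idle. Hence
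$$w(y_{W_1}\cdots y_{W_k})\le\mathsf R_p^{\,\sum_j\max(|W_j|,1)-1},$$
and the test step has margin at most $1/p$. All margins are at most one and tend to zero. So Proposition \ref{pro:real}(2) applies.
\end{proof}

\subsection{Functions vanishing on the set}

\begin{lem}\label{lem:f}
For every tree $T$ there are elements $f_{j,i}\in\AA$ with the following properties.
\begin{enumerate}
\item $f_{j,i}$ vanishes at every point of $E$.
\item If $S$ is a nonzero pseudofunction on $E$ and $j$ is fixed, then $f_{j,i}S\neq0$ for all large $i$.
\item $f_{1,i_1}\cdots f_{k,i_k}=0$ in $\AA$ whenever $(i_1,\dots,i_k)$ is forbidden.
\end{enumerate}
\end{lem}

\begin{proof}
Proposition \ref{pro:real}(1) gives
\begin{equation}\label{eq:three}
\|\chi_cs_n\|_E\le3/\lambda_c\qquad(c\in\CC_n).
\end{equation}
Fix a chain $a=(j,i)$ and let $p\ge p(a)$. Apply \eqref{eq:three} to its continuation step in round $p+1$. By \eqref{eq:AW} and \eqref{eq:D},
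$$\|(1-s_{a,p})\,s_{a,p+1}\|_E\le\tfrac32(p+1)\delta_p\le2^{-p}.$$
Put $u_{a,p}=\prod_{l=p(a)}^p(1-s_{a,l})$, with $u_{a,p(a)-1}=1$. Then
$$u_{a,p}-u_{a,p+1}=u_{a,p-1}\,(1-s_{a,p})\,s_{a,p+1},$$
and $\|u_{a,p(a)}\|_E\le4j$ by \eqref{eq:three}. It follows that $\|u_{a,p}\|_E\le4j\prod_{l\geq1}(1+2^{-l})\le12j$ for all $p$. Therefore $u_{a,p}$ converges in $\AA$ to an element $f_a$, and
\begin{equation}\label{eq:fa}
\|f_a-(1-P_a)\|_E\le25j\,2^{-p(a)},
\end{equation}
where $P_a$ is the polynomial of the initial step of $a$.

(1) This holds because $|1-s_{a,l}|\le1/2$ on $E$ for every $l$.

(2) We have $\|P_a\|_A\le2j$, and the spectrum of $P_a$ lies in $[p(a),\infty)$. Since $\widehat S$ tends to zero, $\widehat{P_aS}(t)\to0$ for each $t$ as $i\to\infty$. By \eqref{eq:fa}, $\widehat{f_aS}(t)\to\widehat S(t)$.

(3) Put $a_j=(j,i_j)$. The tuple has a test step in every late round $p$. Expand each factor $1-s_{a_j,p}$ in monomials, and apply \eqref{eq:three} to the test step. By \eqref{eq:AW} and \eqref{eq:D},
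$$
\Big\|\prod_{j\le k}(1-s_{a_j,p})\Big\|_E\le\frac{3p}{\mathsf R_p}\prod_{j\le k}\ \sum_{W}|A^{(j)}_{W}|\,\mathsf R_p^{\max(|W|,1)}\le2^{-p}.
$$
Here $A_W^{(j)}$ are the coefficients of $1-s_{a_j,p}$. The elements $u_{a_j,p-1}$ are bounded, so $\prod_ju_{a_j,p}\to0$ as $p\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $r_0=1-\sum_{b\ge1}r_b$ and
$$\xi_n(T)=\Big(\sum_{b\ge n}r_b\Big)\Big/\Big(\sum_{b\ge n-1}r_b\Big).$$
Then $\xi_n(T)\le1/4$ by \eqref{eq:lac}, and $E_{\xi(T)}=E\cup(r_0+E)$.

We make every choice in the construction by a fixed rule, depending only on the data available at that point. Any finite number of rounds, and hence of zones, is then determined by the membership in $T$ of finitely many sequences. By \eqref{eq:Delta}, each $r_b$ is a uniform limit of locally constant functions of $T$. Hence $\xi(T)$ is continuous.

A nonzero pseudofunction is never supported by one point. Multiplying by a smooth function supported in $(0,1/2)$ or $(1/2,1)$ therefore shows that $E_{\xi(T)}$ supports a nonzero pseudofunction if and only if $E$ does. The same holds for Rajchman measures.

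(1) If $T$ has an infinite branch, use Lemma \ref{lem:ill} and \eqref{eq:PF}. Conversely, let $S\neq0$ be a pseudofunction on $E$. Applying Lemma \ref{lem:f}(2) repeatedly, we find $i_1,i_2,\dots$ with
$$f_{k,i_k}\cdots f_{1,i_1}S\neq0\quad\text{for all }k.$$
By Lemma \ref{lem:f}(3), no tuple $(i_1,\dots,i_k)$ is forbidden. The sequences in $T$ that are bounded termwise by $(i_j)$ thus form an infinite, finitely branching tree. By K\"onig's lemma, $T$ has an infinite branch.

(2) If $S$ is a Rajchman measure on $E$, then $f_{1,i}S=0$ for all $i$ by Lemma \ref{lem:f}(1). So $S=0$ by Lemma \ref{lem:f}(2).

(3) Take $S$ from Lemma \ref{lem:ill}, and let $f\in A$ represent some $f_{1,i}$ with $fS\ne0$. There is a smooth $\varphi$ supported in $(0,1/2)$ with $\langle S,f\varphi\rangle\neq0$. Since $f\varphi$ vanishes on $E_{\xi(T)}$, spectral synthesis fails.
\end{proof}

\section{Proof of Theorem \ref{thm:complete} and other results}\label{sec:rest}

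\begin{proof}[Proof of Theorems \ref{thm:complete} and \ref{thm:PS}]
The closed sets of uniqueness form a coanalytic subset of the space of compact sets \cite[Chapter IV]{KL}, and $\xi\mapsto E_\xi$ is continuous. So the set in Theorem \ref{thm:complete} is coanalytic. The well-founded trees form a complete coanalytic set \cite[32.B]{Ke}, and Theorem \ref{thm:main}(1) reduces them continuously to this set. Theorem \ref{thm:PS} follows by applying Theorem \ref{thm:main} to any tree with an infinite branch.
\end{proof}

For Theorem \ref{thm:normal} we use the criterion of Davenport, Erd\H os and LeVeque \cite{DEL}. It says that $\mu$-almost every point is normal in base $b$ provided that, for every nonzero integer $h$,
\begin{equation}\label{eq:DEL}
\sum_{N\ge1}N^{-3}\sum_{0\le m,n<N}\big|\widehat\mu(h(b^n-b^m))\big|<\infty .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:normal}]
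Let $\xi=\xi(T)$ and $\mu=\mu_\xi$. We return to the notation of Section \ref{sec:II}. The number $|\widehat\mu(t)|$ is the product of the factors $|\cos\pi tr|$ over $r=r_0,r_1,\dots$.

Suppose that $q_j/2\le|t|<q_{j+1}/2$, and keep only the factors of the filler bits of zone $j$. Their lengths differ from $a_{j,i}/q_{j+1}$ by at most $\Delta_{j+1}$ in total, and $|t|\Delta_{j+1}\le1/q_{j+1}$ by \eqref{eq:N}. Lemma \ref{lem:filler} gives
$$|\widehat\mu(t)|\le\psi\big(\ell_j|t|/(2q_j)\big)+\pi/q_{j+1}.$$
By \eqref{eq:N}, $\log(1/\ell_j)\le\sqrt{\log q_j}$ and $q_{j+1}\ge q_j^2$. For large $|t|$ it follows that
$$|\widehat\mu(t)|=O\big((\log|t|)^{-\kappa/2}\big),$$
unless $\log|t|$ is within $2\sqrt{\log|t|}$ of some $\log q_j$.

Fix the base $b$ and $h\neq0$. For $m<n$ we have $\log|h(b^n-b^m)|=n\log b+O(1)$. So the exceptional case occurs for only $O(\sqrt N\log N)$ values of $n<N$. The inner sum in \eqref{eq:DEL} is thus $O(N^{2-c})$ for some $c>0$, and $\mu$-almost every point is absolutely normal.

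Since $\mu$ has support $E_\xi$, these points are dense in $E_\xi$. Put $l_n=\xi_1\cdots\xi_n$ and $d=\liminf n\log2/\log(1/l_n)$. The natural covers give $\dim_{\rm H}E_\xi\le d$. An interval $I$ with $l_{n+1}\le|I|<l_n$ has $\mu(I)\le2^{1-n}$. For any $d'<d$ this is at most $4|I|^{d'}$ when $n$ is large. By the mass distribution principle, every set of full $\mu$-measure has dimension at least $d$.

Hence $E_{\xi(T)}$ is an absolutely normal set of uniqueness exactly when $T$ is well-founded. This proves the last assertion.
\end{proof}

\section{Discussions and open problems}\label{sec:open}

Theorem \ref{thm:complete} contrasts with the corresponding problem for measures. By the basis theorem of Kechris and Louveau \cite[Chapter VIII]{KL}, a closed set without nonzero Rajchman measures is a countable union of closed sets $F$ satisfying
$$\inf\Big\{\limsup_{|t|\to\infty}|\widehat\nu(t)|:\ \nu\text{ is a probability measure on }F\Big\}>0 .$$
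A symmetric set is a finite union of translates of each of its basic pieces. By Baire's theorem, a symmetric set without nonzero Rajchman measures therefore satisfies this condition itself. So (B) is a Borel condition on $\xi$, while (A) is not.

Our narrow zones force $\inf_n\xi_n=0$, and the proof says nothing about ratios bounded away from zero.

\smallskip
\noindent{\bf (Qu 1):} Are (A) and (B) equivalent when $\inf_n\xi_n>0$?
\smallskip

For the same reason, Theorem \ref{thm:PS} does not decide the case of a constant ratio.

\smallskip
\noindent{\bf (Qu 2):} Can a symmetric set with constant ratio fail spectral synthesis?
\smallskip

Finally, one may ask whether Meyer's condition marks the exact boundary of the phenomenon found here.

\smallskip
\noindent{\bf (Qu 3):} Let $c_n\in(0,1/2)$ satisfy $\sum c_n^2=\infty$. Does Theorem \ref{thm:complete} remain true among the sequences with $\xi_n\le c_n$ for all $n$?

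\end{document}
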